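\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\nn}{\mathbf{n}}

\begin{document}

\title[Pair correlations for smooth open billiards]{Pair correlations of periodic rays\\ for arbitrary smooth open billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count pairs of periodic rays outside several strictly convex obstacles in $\R^N$ whose lengths differ by a number in a given interval. We show that the asymptotic formula of Petkov and Stoyanov holds for every smooth obstacle satisfying the no-eclipse condition, in every dimension, with a remainder estimate and for exponentially short intervals. No pinching, non-flatness or regularity of the invariant laminations is assumed. The main step is a Dolgopyat type estimate for all such billiards.
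\end{abstract}

\maketitle

\noindent{\bf Key words:} open billiard, periodic rays, pair correlation, Ruelle operator.

\section{Introduction}

Pollicott and Sharp \cite{PoS2} counted pairs of closed geodesics on a negatively curved surface, ordered by word length, whose difference of lengths lies in a shrinking interval. Petkov and Stoyanov \cite[Theorem 2]{PS1} obtained the analogous formula for open billiards and subexponentially shrinking intervals. They assumed Dolgopyat type estimates and Lipschitz stable and unstable laminations. Under hypotheses of the same kind, exponentially short intervals are treated in \cite[Proposition 5]{PS1} for pairs with equal numbers of reflections, and in \cite{PS2} for single rays.

These hypotheses hold in the plane \cite{St1}. In higher dimensions Stoyanov \cite{St2,St3} verified them under a pinching condition, which holds for instance when the obstacles are far apart and their mutual distances are nearly equal. For contact \emph{Anosov} flows, estimates without pinching are given in the preprints of Stoyanov \cite{St4} and Wu \cite{W}. They do not cover open billiards, where the trapped set meets an unstable manifold in a Cantor set which may lie in a proper submanifold \cite[Example 2.1]{St3}. In this paper we remove all the dynamical hypotheses when the boundary is smooth.

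Here is the setting. Let $K_1,\dots,K_{\kappa_0}\subset\R^N$, $N\ge2$, $\kappa_0\ge3$, be disjoint compact convex bodies whose boundaries are $C^\infty$ and have positive definite second fundamental form. Our only assumption is the no-eclipse condition
\[
\text{(H)}\qquad K_i\cap\operatorname{conv}(K_j\cup K_k)=\emptyset\quad\text{whenever } i\ne j,\ i\ne k .
\]
For an oriented primitive periodic ray $\gamma$ in the exterior of $K=\bigcup K_i$, let $T_\gamma$ be its length and $|\gamma|$ its number of reflections. Put $h_0=\log(\kappa_0-1)$ and
\[
\pi(n,[a,b])=\#\{(\gamma,\gamma'):\ |\gamma|,|\gamma'|\le n,\ a\le T_\gamma-T_{\gamma'}\le b\}.
\]

\begin{thm}
There are $\beta,\eta>0$ such that, uniformly in $n\ge1$ and $a\le b$,
\begin{equation}\label{main}
\pi(n,[a,b])=\frac{e^{2h_0(n+1)}}{\sqrt{2\pi}\,\beta\,(e^{h_0}-1)^2\,n^{5/2}}
\left(\int_a^b e^{-z^2/2\beta^2n}\,dz+O\Big(\frac{b-a}{n}+e^{-\eta n}\Big)\right).
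\end{equation}
\end{thm}

In particular, the conclusion of \cite[Theorem 2]{PS1} for the intervals $[z+\epsilon_na,z+\epsilon_nb]$ holds, uniformly in $z\in\R$, whenever $\epsilon_n\to0$ and $\epsilon_ne^{\eta n}\to\infty$.

Let $\Sigma$ be the space of sequences $x=x_0x_1\dots$ in $\{1,\dots,\kappa_0\}$ with $x_j\ne x_{j+1}$, and let $\sigma$ be the shift. Periodic orbits of $\sigma$ correspond bijectively to the rays $\gamma$ \cite{I}. Let $\cF_\vartheta$ be the usual H\"older space on $\Sigma$, with norm $\|\cdot\|_\vartheta=\|\cdot\|_\infty+|\cdot|_\vartheta$. We write $g_n=\sum_{j<n}g\circ\sigma^j$, $L_g\psi(x)=\sum_{\sigma y=x}e^{g(y)}\psi(y)$, and $P(g)$ for the pressure \cite{PP}. In Sect.~2 we construct $\theta\in(0,1)$ and $f\in\cF_\theta$ such that $f_n(x)$ is the length of the corresponding ray when $\sigma^nx=x$.

\begin{thm}
Let $\vartheta\in[\theta,1)$, $t_1>0$, and let $g\in\cF_\vartheta$ be real. There are $C,A>0$ and $\rho\in(0,1)$, locally uniform in $g$, such that
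\begin{equation}\label{dolg}
\|L^n_{g+itf}\|_\vartheta\le C|t|^A\rho^ne^{nP(g)},\qquad |t|\ge t_1,\ n\ge0 .
\end{equation}
\end{thm}

\begin{cor}
If $h$ is the topological entropy of the billiard flow, then $\#\{\gamma:T_\gamma\le T\}=\operatorname{li}(e^{hT})+O(e^{cT})$ for some $c<h$.
\end{cor}

The proof of Theorem 2 compares two effects of changing the distant future of a ray: the temporal distance, and the displacement of the present reflection point. Cancellation requires lower bounds for the first, while only the second has an obvious lower bound on its rate of decay. In Sect.~3 we show that suitable envelopes of the two are comparable. One inequality comes from time reversal and the other from Yomdin's quantitative Sard theorem \cite{Y}. Neither uses the shape of the trapped set. In Sect.~4 we deduce that cancellation is available at a positive proportion of times, and prove Theorem 2. Sect.~5 contains the counting arguments, and Sect.~6 two open problems.

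Several ingredients are due to others. The wave fronts of Sect.~2 go back to Ikawa \cite{I}. Time reversal at a perpendicular reflection was used by Stoyanov \cite{St3} to prove non-integrability. The cancellation scheme is that of Dolgopyat \cite{D}, and scales adapted to the temporal distance were used by Tsujii and Zhang \cite{TZ}. Wu \cite{W} combines a graded estimate for functions of plaques with compactness, and counts good scales along paths. Lemmas 3 and 4 and the plan of Sect.~4 are close to this in spirit, but the geometric inputs of \cite{W} (rectangles built on full balls in the plaques, and zero mass of hypersurfaces) are not available here. Sect.~5 follows \cite{PoS1,PoS2}.

\section{Symbolic coding by wave fronts}

A \emph{word} is a finite string with no two equal neighbours, and all concatenations below are assumed to have this property. We write $|w|$, $\bar w$ and $[w]$ for the length, the reversal and the cylinder of $w$. Positive constants $C,c$ may change from line to line. For a smooth map $h$ on $K_i$ and $Y\subset K_i$ put $|h|_{m,Y}=\max_{1\le k\le m}\sup_Y\|D^kh\|$ and $|h|_m=|h|_{m,K_i}$.

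\subsection{Shortest paths}
For $p\in K_i$ and $j\ne i$, let $S_j(p)$ be the convex hull of the unit vectors pointing from $p$ to $K_j$. Every vector of $S_j(p)$ is nonzero and points to $K_j$. By (H) and compactness,
\begin{equation}\label{ecl}
|a+b|\ge c\qquad(a\in S_j(p),\ b\in S_k(p),\ j,k\neq i).
\end{equation}
Let $\cO_{ij}$ be the convex set of smooth convex functions $\Psi$ on $K_i$ with $-\nabla\Psi(p)\in S_j(p)$ for all $p$. For $\Psi\in\cO_{ij}$, $\Phi\in\cO_{ik}$ and $v=v_0\dots v_{n-1}$ with $v_{n-1}\ne i$, set
\[
\ell(\Phi,\Psi)=\min_{K_i}(\Phi+\Psi),\qquad
\cT_v\Psi(p_0)=\min_{p_1,\dots,p_n}\Big(\sum_{k<n}|p_{k+1}-p_k|+\Psi(p_n)\Big),
\]
where $p_k\in K_{v_k}$ for $k<n$ and $p_n\in K_i$.

In both problems we minimize a convex function $W$ whose partial gradients have length at least $c$, by \eqref{ecl}. So the points of a minimizer $\mathbf p$ lie on the boundary, and $-\partial_{p_k}W=\mu_k\nn(p_k)$, where $\mu_k\ge c$ and $\nn$ is the outer normal. Positivity of the curvature gives
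\begin{equation}\label{quad}
W(\mathbf p')-W(\mathbf p)\ge c\sum_k|p_k'-p_k|^2 .
\end{equation}
Thus the minimizer is unique, and the Hessian $\mathcal H$ of $W$ on the product of the boundaries satisfies $\mathcal H\ge c$ there. The minimizer depends smoothly on the data, also under small $C^2$ perturbations leaving $\cO_{ij}$.

Denote the minimizer of the first problem by $q(\Phi,\Psi)$, and the last point $p_n$ in the second by $p_{v,\Psi}(p_0)$. Then
\begin{equation}\label{first}
D_\Phi\ell(\Phi,\Psi)[h]=h(q(\Phi,\Psi)),\qquad D\cT_v(\Psi)[h]=h\circ p_{v,\Psi}.
\end{equation}
The function $\cT_v\Psi$ is convex, and $-\nabla\cT_v\Psi(p_0)$ is the unit vector pointing to $p_1$. Hence $\cT_v$ preserves $\cO=\bigcup\cO_{ij}$, and $\cT_{vv'}=\cT_v\cT_{v'}$.

\begin{lem}
There are $\theta\in(0,1)$, $n_0\ge2$ and numbers $B_m$ such that the sets $\cV_{ij}=\{\Psi\in\cO_{ij}:\|D^m\Psi\|_\infty\le B_m\text{ for all }m\ge2\}$ are nonempty and their union $\cV$ satisfies $\cT_v\cV\subset\cV$ for $|v|\ge n_0$. Moreover, if $\Psi\in\cV$, $|v|=n$ and $Y$ is the image of $p_{v,\Psi}$, then $|p_{v,\Psi}|_m\le C_m\theta^n$ and
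\begin{equation}\label{der}
|D^k\cT_v(\Psi)[h_1,\dots,h_k]|_m\le C_{k,m}\theta^n\prod_l|h_l|_{m+k-1,Y}\qquad(k,m\ge1).
\end{equation}
\end{lem}

\begin{proof}
The matrix $\mathcal H$ is block tridiagonal, with off-diagonal blocks bounded independently of $v$ and $\Psi\in\cO$. Conjugation by $\operatorname{diag}(e^{ak})$ changes it by $O(a)$, so the inverse stays bounded for small $|a|$. Therefore $\|(\mathcal H^{-1})_{kl}\|\le C\theta_0^{|k-l|}$ with $\theta_0<1$. Fix $\theta\in(\theta_0,1)$. Then $\mathcal H^{-1}$ is uniformly bounded for each of the norms $\sup_k|\xi_k|$ and $\sup_k\theta^{-k}|\xi_k|$. In particular $\|Dp_{v,\Psi}\|\le C\theta^n$ on all of $\cO$. Choose $n_0$ so that this is at most $1/2$ for $n\ge n_0$.

Since $\cT_v\Psi$ is convex and is a minimum of functions $|\cdot-p_1|+\mathrm{const}$, its Hessian is bounded independently of $v$ and $\Psi$. For $m\ge3$ differentiate the minimal value $m$ times in $p_0$. The terms with derivatives of $\mathbf p$ of order $m$ or $m-1$ vanish, by the critical point equation and its first derivative. Hence, for $n_0\le|v|<2n_0$,
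\[
\|D^m\cT_v\Psi\|_\infty\le2^{-m}\|D^m\Psi\|_\infty+C,
\]
where $C$ depends only on $m$ and on a bound for $|\Psi|_{m-1}$. We can thus choose the $B_m$ inductively, and so large that $\cV_{ij}$ contains the distance from a point of $K_j$. Longer words are concatenations of words of these lengths.

Finally, replace $\Psi$ by $\Psi+\sum s_lh_l$ and differentiate the critical point equation $d$ times in $(p_0,s)$. This expresses the $k$th block of $\mathcal H\,\partial^d\mathbf p$ through products of lower derivatives of $p_{k-1},p_k,p_{k+1}$. The $h_l$ enter only through their derivatives of orders $1,\dots,d$ at $p_n$. By induction all derivatives of $p_k$ are uniformly bounded. If a $p_0$-derivative is present, every product has a factor containing one, and the weighted norm gives the bound $O(\theta^k)$. Together with \eqref{first} this proves both estimates.
\end{proof}

\subsection{Fronts and the roof function}
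Fix points $o_i\in K_i$. From now on we subtract constants so that functions on $K_i$, including $\cT_v\Psi$, vanish at $o_i$. Then $\cV_{ij}$ is convex and compact in $C^\infty$. By Lemma 1, for $x\in\Sigma$ the sets $\cT_{x_0\dots x_{n-1}}\cV_{x_nx_{n+1}}$ converge to a single function $\Psi_x\in\cV_{x_0x_1}$. We have $|\nabla\Psi_x|=1$, $\Psi_{vx}=\cT_v\Psi_x$, and
\begin{equation}\label{hol}
|\Psi_x-\Psi_y|_m\le C_m\theta^n\quad\text{if $x,y$ have the same first $n\ge1$ symbols.}
\end{equation}
For $x_0=y_0$ write $\ell(y,x)=\ell(\Psi_y,\Psi_x)$ and $q(y,x)=q(\Psi_y,\Psi_x)$. The latter is the present reflection point of the ray with future $x$ and reversed past $y$.

Let $f^0(x)=\min_{p\in K_{x_1}}(|o_{x_0}-p|+\Psi_{\sigma x}(p))$ be the constant subtracted in $\Psi_x=\cT_{x_0}\Psi_{\sigma x}$. Then $f^0\in\cF_\theta$. If $x=vx$, a fixed point of $p_{v,\Psi_x}$ gives a closed polygon obeying the reflection law. This is the periodic ray coded by $x$, and its length is $f^0_{|v|}(x)$.

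For $x\in[i]$, $y\in[k]$, $i\ne k$, minimize $\Psi_x(p)+|p-p^+|+\Psi_y(p^+)$ over $K_i\times K_k$ in the two possible orders. This gives
\begin{equation}\label{shift}
\ell(y,kx)+f^0(kx)=\ell(iy,x)+f^0(iy),\qquad q(y,kx)=p_{i,\Psi_y}(q(iy,x)).
\end{equation}
Fix $y^i\in[i]$ for each $i$ and define the roof function
\[
f(x)=f^0(x)+\ell(y^{x_0},x)-\ell(y^{x_1},\sigma x).
\]
It is cohomologous to $f^0$. Iterating \eqref{shift}, we get
\begin{equation}\label{roof}
f_{|v|}(vx)=\ell(y(v),x)-\ell(y^{x_0},x)+\mathrm{const},
\end{equation}
where $y(v)\in[x_0\bar v]$ and the constant depend only on $v$ and $x_0$.

For $x,x',y\in[i]$ define the \emph{displacement} $u_{x,x'}(y)=q(y,x)-q(y,x')$.

\begin{lem}
There is $\lambda\in(0,1)$ such that for $x,x'\in[i]$:
\begin{enumerate}
\item[(a)] $|u_{kx,kx'}(y)|\ge\lambda|u_{x,x'}(iy)|$ for $y\in[k]$, $k\neq i$;
\item[(b)] $|u_{x,x'}|\ge c$ on $[i]$ if $x_1\ne x_1'$;
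\item[(c)] $2\ell(x,x')-\ell(x,x)-\ell(x',x')\ge c|u_{x,x'}(x)|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Write $p=q(iy,x)$, $p^+=q(y,kx)$ and $p=p^++se$ with $s>0$, $|e|=1$. Use primes for $x'$, and put $\epsilon=|u_{kx,kx'}(y)|$. The vector $e$ is the mirror image of $\nabla\Psi_y(p^+)$ in the tangent plane at $p^+$, so $|e-e'|\le C\epsilon$ and $p'-p=(s'-s)e+O(\epsilon)$. Now $\nn(p)\cdot e\le-c$ by the reflection law and \eqref{ecl}, while $\nn(p)\cdot(p'-p)\le0$ by convexity. Hence $s-s'\le C\epsilon$. By symmetry $|s-s'|\le C\epsilon$, and so $|p-p'|\le C\epsilon$.

(b) If $q(y,x)=q(y,x')=p$, the reflection law gives $\nabla\Psi_x(p)=\nabla\Psi_{x'}(p)$. Then a half-line from $p$ meets both $K_{x_1}$ and $K_{x_1'}$, contrary to (H). Compactness gives the uniform bound.

(c) Let $p=q(x,x')$. Add $2\Psi_{x'}(p)\ge\ell(x',x')$ to the inequality $2\Psi_x(p)\ge\ell(x,x)+c|p-q(x,x)|^2$ given by \eqref{quad}.
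\end{proof}

\section{Relationship between temporal distances and displacements}

For $|w|\ge2$ put
\[
\Delta(w)=\max|\ell(y,x)-\ell(y,x')-\ell(y',x)+\ell(y',x')|,\qquad U(w)=\max|u_{x,x'}(y)|,
\]
the maxima being over $x,x'\in[w]$ and $y,y'\in[w_0]$. Both are positive by Lemma 2. By \eqref{shift}, $\Delta(\bar w)=\Delta(w)$. Consequently $\Delta(w)\le\Delta(w')$ for every subword $w'$ of $w$. For $0<\alpha<1$ let
\[
\Delta_\alpha(w)=\max\alpha^{|w|-|w'|}\Delta(w'),\qquad U_\alpha(w)=\max\alpha^{|w|-|w'|}U(w'),
\]
where $w'$ runs over the suffixes of $w$ with $|w'|\ge2$.

\begin{prop}
For every $\alpha\in(0,1)$ there is $C$ such that for all $v,w$:
\begin{enumerate}
\item[(a)] $C^{-1}U_\alpha(w)\le\Delta_\alpha(w)\le CU_\alpha(w)$;
\item[(b)] $\Delta(vw)\le C\theta^{|v|}\Delta_\alpha(w)$;
\item[(c)] $|u_{x,x'}(y)-u_{x,x'}(y')|\le C\theta^mU_\alpha(w)$ if $x,x'\in[w]$ and $y,y'\in[w_0]$ have the same first $m$ symbols.
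\end{enumerate}
\end{prop}

The proof occupies this section. Fix an integer $r\ge2$ with $\theta^{(r-1)/4}<\alpha/2$. Constants may depend on $r$.

\subsection{Functions of a front}
A \emph{test function} is a function $F$ on a neighbourhood of $\cV_{ij}$ in $C^\infty$, with jointly continuous directional derivatives up to order $r$, for which
\[
\|F\|=\max_{1\le k\le r}\sup\{|D^kF(\Psi)[h_1,\dots,h_k]|:\ \Psi\in\cV_{ij},\ |h_l|_{r+2k}\le1\}<\infty .
\]
Let $\cD_{ij}$ be the space of finitely supported real measures on $[ij]$ of total mass zero. For $\nu\in\cD_{ij}$ put $\nu(F)=\int F(\Psi_x)\,d\nu(x)$ and $\|\nu\|=\sup_{\|F\|\le1}|\nu(F)|$. The unit ball of any of these spaces is denoted by $\cB$. A \emph{dipole} is a measure $\delta_x-\delta_{x'}\in\cD_{ij}$. Dipoles have uniformly bounded norms, since $\cV_{ij}$ is convex and bounded. Let $v_*\nu$ be the image of $\nu$ under $x\mapsto vx$, so that $(v_*\nu)(F)=\nu(F\circ\cT_v)$.

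\begin{lem}
If $|v|=n\ge n_0$, then $\|v_*\nu\|\le C\theta^n\|\nu\|$, and $v_*\cB$ is a finite union of sets of diameter at most $C\theta^{rn}$.
\end{lem}

\begin{proof}
Let $|h_l|_{r+2k}\le1$. By the chain rule, $D^k(F\circ\cT_v)[h_1,\dots,h_k]$ is a sum of terms $D^dF[e_1,\dots,e_d]$, $d\le k$, in which each $e_l$ is a derivative of $\cT_v$ of order at most $k-d+1$. By \eqref{der}, $|e_l|_{r+k+d}\le C\theta^n$. This proves the first claim.

For the second claim there are three kinds of terms. If $d=k=r$, the term is $O(\theta^{rn}\|F\|)$. If $d<k$, the $e_l$ are bounded in $|\cdot|_{r+2d+1}$. If $d=k<r$, then $e_l=h_l\circ p_{v,\Psi}$ up to a constant. Replace $h_l$ by its Taylor polynomial $\tilde h_l$ of degree $r+2k-1$ at a point of the image $Y$ of $p_{v,\Psi}$. On $Y$ we have $\|D^j(h_l-\tilde h_l)\|\le C\theta^{(r+2k-j)n}$, and all derivatives of $p_{v,\Psi}$ are $O(\theta^n)$. So $e_l$ changes by $O(\theta^{rn})$ in $|\cdot|_{r+2k}$ and becomes bounded in $|\cdot|_{r+2k+1}$. Altogether,
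\[
\|F\circ\cT_v\|\le C\theta^{rn}\|F\|+C\sup\{|D^dF(\Psi)[e_1,\dots,e_d]|:\ 1\le d<r,\ \Psi\in\cV,\ |e_l|_{r+2d+1}\le1\}.
\]
By the Arzel\`a--Ascoli theorem we may restrict the $e_l$ to a finite net, at the cost of $\theta^{rn}\|F\|$. Using the bound on $D^{d+1}F$, we may then restrict $\Psi$ to a finite net as well. Thus there are finitely many bounded linear functionals $\Lambda_j$ with
\[
|(v_*\nu)(F)|\le C\theta^{rn}\|F\|+\max_j|\Lambda_jF|\qquad(\nu\in\cB).
\]
By the Hahn--Banach theorem, $v_*\nu$ is within $C\theta^{rn}$ of the compact set $\{\sum a_j\Lambda_j:\sum|a_j|\le1\}$.
\end{proof}

\subsection{Relaxed seminorms}
The norm $\|\nu\|$ sees parts of the fronts which no trapped ray visits. We now discard them. For $\nu\in\cD_{ij}$ and $y\in[i]$ put
\[
G_\nu(\Phi)=\int\ell(\Phi,\Psi_x)\,d\nu(x),\qquad G_\nu(y)=G_\nu(\Psi_y),\qquad u_\nu(y)=\int q(y,x)\,d\nu(x),
\]
and define the seminorms
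\[
\Delta(\nu)=\operatorname*{osc}_{y\in[i]}G_\nu(y),\qquad U(\nu)=\sup_{y\in[i],\ |h|_1\le1}\Big|\int h(q(y,x))\,d\nu(x)\Big|.
\]
Always $|u_\nu|\le U(\nu)$, and $U(\nu)=\max|u_\nu|$ for a dipole. So $\Delta(w)$ and $U(w)$ are the maxima of $\Delta(\nu)$ and $U(\nu)$ over the dipoles supported in $[w]$. By \eqref{shift} and Lemma 1,
\begin{equation}\label{mono}
\Delta(v_*\nu)=\operatorname*{osc}_{[i\bar v]}G_\nu\le\Delta(\nu),\qquad U(v_*\nu)\le CU(\nu).
\end{equation}
Let $\|\cdot\|_\Delta$ and $\|\cdot\|_*$ be the Minkowski functionals of the closures of $\cB$ in $\cD_{ij}$ for the seminorms $\Delta$ and $\Delta+U$, respectively. Then $\|\nu\|_\Delta\le\|\nu\|_*\le\|\nu\|$.

\begin{lem}
Let $|v|=n\ge n_0$. The map $v_*$ has norm at most $C\theta^n$ for both $\|\cdot\|_\Delta$ and $\|\cdot\|_*$, and
\begin{equation}\label{LY}
\begin{split}
\|v_*\nu\|_\Delta&\le C\theta^{rn}\|\nu\|_\Delta+C_n\Delta(\nu),\\
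\|v_*\nu\|_*&\le C\theta^{rn}\|\nu\|_*+C_n(\Delta(\nu)+U(\nu)).
\end{split}
\end{equation}
Moreover, for $\nu,\nu'\in\cD_{ij}$ and $y,y'\in[i]$ with the same first $m$ symbols,
\begin{gather}
\Delta(\nu)\le C\|\nu\|_\Delta,\qquad\Big|\iint\ell\,d\nu\,d\nu'\Big|\le C\|\nu\|_\Delta\|\nu'\|_\Delta,\label{pair}\\
|u_\nu(y)|\le C\|\nu\|_*,\qquad|u_\nu(y)-u_\nu(y')|\le C\theta^m\|\nu\|_* .\label{uhol}
\end{gather}
\end{lem}

\begin{proof}
Let $\mathfrak p$ be $\Delta$ or $\Delta+U$, and let bars denote $\mathfrak p$-closures. By \eqref{mono}, $v_*$ is $\mathfrak p$-continuous. So Lemma 3 gives the first claim. It also covers $v_*\overline\cB$ by finitely many $\mathfrak p$-closed sets $A_j$ with $A_j-A_j\subset\epsilon\overline\cB$, where $\epsilon=C\theta^{rn}$. If $\nu\in\overline\cB$ and $\mathfrak p(\nu)$ is small enough, then $v_*\nu$ avoids every $A_j$ which does not contain $0$. Hence $v_*\nu\in\epsilon\overline\cB$. By homogeneity we get \eqref{LY}.

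By implicit differentiation, the derivatives of total order $d\ge1$ of $\ell(\Phi,\Psi)$ and $q(\Phi,\Psi)$ in the directions $h_1,\dots,h_d$ are bounded on $\cV$ by $C_d\prod|h_l|_d$. Since $k+k'\le r+2\min(k,k')$ for $k,k'\le r$, this gives
\begin{equation}\label{G}
\|G_\nu\|\le C\|\nu\|\quad\text{on each }\cV_{ik}.
\end{equation}
With \eqref{hol}, it also gives \eqref{pair} and \eqref{uhol} with the norm $\|\cdot\|$ on the right. The left sides of \eqref{pair} are $\Delta$-continuous in each measure separately, and those of \eqref{uhol} are $U$-continuous. So we may pass to the closures.
\end{proof}

\subsection{Time reversal}

\begin{lem}
There is $s\ge n_0$ such that for every dipole $\nu$ and $|v|=s$,
\begin{equation}\label{LYD}
\|v_*\nu\|_*\le\tfrac12\|\nu\|_*,\qquad\|v_*\nu\|_*\le\tfrac12\theta^{rs/2}\|\nu\|_*+C\Delta(\nu).
\end{equation}
\end{lem}

\begin{proof}
Let $\nu=\delta_x-\delta_{x'}$. Lemma 2(c) and \eqref{pair} give $|u_\nu(x)|\le C\|\nu\|_\Delta$. Given $y\in[x_0]$ and $m\ge n_0$, let $z=y_m\dots y_1$ and $y'=y_0\dots y_{m-1}zx$. By Lemma 2(a) and the same bound for $z_*\nu$,
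\[
|u_\nu(y')|\le\lambda^{-m}|u_{z_*\nu}(zx)|\le C_m\|\nu\|_\Delta .
\]
Since $y$ and $y'$ begin with the same $m$ symbols, \eqref{uhol} yields
\[
U(\nu)\le C\theta^m\|\nu\|_*+C_m\|\nu\|_\Delta .
\]

Fix $n$ large, and then $m$ large. Let $a_j$ and $b_j$ be the seminorms $\|\cdot\|_*$ and $\|\cdot\|_\Delta$ of the image of $\nu$ under $j$ successive words of length $n$. Then \eqref{mono}, \eqref{LY} and \eqref{pair} give
\[
a_{j+1}\le\theta^{3rn/4}a_j+Cb_j,\qquad b_{j+1}\le\theta^{3rn/4}b_j+C\Delta(\nu).
\]
As $b_0\le a_0$, we get $a_j\le C(j+1)\theta^{3rnj/4}a_0+C\Delta(\nu)$. Take $s=nj$ with $j$ large.
\end{proof}

\subsection{Near-critical values}
We use the following theorem of Yomdin (\cite{Y}; see also \cite[Ch.~1]{YC}). If $\mathsf P$ is a polynomial of degree less than $r$ on a ball of radius $\varrho$ in $\R^d$, then its values at the points where $|\nabla\mathsf P|\le\epsilon$ can be covered by $M(d,r)$ intervals of length $\epsilon\varrho$.

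\begin{lem}
There are $M,C$ with the following property. If $\nu\in\cD_{ij}$, $\|\nu\|_*\le1$ and $n\ge n_0$, then the values of $G_\nu$ on any cylinder of length $2n+1$ in $[i]$ lie in $M$ intervals of length $C(\theta^{(r-1)n}+U(\nu))$.
\end{lem}

\begin{proof}
Changing $\nu$ by at most $\theta^{rn}$ in the seminorm $\Delta+U$, we may assume $\|\nu\|\le1$. Write the cylinder as $[vw]$ with $|v|=n$, fix $y^*\in[w]$, and put $\Phi=\Psi_{y^*}$ and $F=G_\nu\circ\cT_v$. Then $G_\nu(vy)=F(\Psi_y)$. By \eqref{G} and \eqref{der}, $\|F\|\le C$. By \eqref{first},
\[
|DF(\Psi_y)[h]|\le CU(\nu)|h|_1\qquad(y\in[w]).
\]

Let $\mathsf P(h)=\sum_{k<r}D^kF(\Phi)[h,\dots,h]/k!$. For $y\in[w]$ the function $h_y=\Psi_y-\Phi$ is $O(\theta^n)$ in every norm $|\cdot|_m$. Taylor's formula along the segment from $\Phi$ to $\Psi_y$ gives
\begin{equation}\label{taylor}
G_\nu(vy)=\mathsf P(h_y)+O(\theta^{rn}),\qquad|D\mathsf P(h_y)[h]|\le C(\theta^{(r-1)n}+U(\nu))|h|_{3r}.
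\end{equation}
By \eqref{der}, the forms $D^kF(\Phi)$, $1\le k<r$, are uniformly bounded for the seminorm $|\cdot|_{3r,Y}$, where the image $Y$ of $p_{v,\Phi}$ has diameter $O(\theta^n)$. Let $\tilde h_y$ be the Taylor polynomial of $h_y$ of degree $4r$ at a point of $Y$, taken modulo constants. Then $|h_y-\tilde h_y|_{3r,Y}\le C\theta^{rn}$, so \eqref{taylor} also holds with $\tilde h_y$ in place of $h_y$. The $\tilde h_y$ lie in a fixed ball of a fixed finite-dimensional space. Apply Yomdin's theorem to the restriction of $\mathsf P$ to this space.
\end{proof}

\begin{proof}[Proof of Proposition 1]
We first show that for every dipole $\nu$ and $|v|=4ns$,
\begin{equation}\label{LYU}
\|v_*\nu\|_*\le C\theta^{(r-1)ns}\|\nu\|_*+CU(\nu),
\end{equation}
with $C$ independent of $n$. Multiply $\nu$ by a constant so that $\|\nu\|_*=1$. Let $\nu_j$ be its image under the last $js$ symbols of $v$, and let $a_j=\|\nu_j\|_*$. Put $\epsilon=\theta^{(r-1)ns}+U(\nu)$. By Lemma 6 and \eqref{mono}, there are $M^2$ numbers such that each $\Delta(\nu_j)$, $2n\le j<4n$, is within $C\epsilon$ of one of them.

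Call such a $j$ \emph{slow} if $a_{j+1}>\theta^{rs/2}a_j$. For slow $j$, \eqref{LYD} and \eqref{pair} give $ca_j\le\Delta(\nu_j)\le Ca_j$. We may assume that $a_{4n}\ge C'\epsilon$ with $C'$ a large constant, since otherwise \eqref{LYU} holds. Then for slow $j$ the number $a_j$ is comparable to one of the $M^2$ numbers. As $a_{j+1}\le a_j/2$ for all $j$, the number of slow $j$ is bounded independently of $n$. Therefore $a_{4n}\le C\theta^{rns}$, which proves \eqref{LYU}.

By \eqref{LYD} and the choice of $r$,
\[
\|v_*\nu\|_*\le(\alpha/2)^{|v|}\|\nu\|_*+C\Delta(\nu)
\]
for all $v$ of one fixed length. By \eqref{LYU} with $n$ large, the same holds with $U$ in place of $\Delta$, for another fixed length. Iterate each inequality along $w$, starting from a suffix of bounded length. Since $\Delta_\alpha(w),U_\alpha(w)\ge c\alpha^{|w|}$, every dipole supported in $[w]$ satisfies
\[
\|\nu\|_*\le C\min(\Delta_\alpha(w),U_\alpha(w)).
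\]
All three assertions now follow from Lemma 4. For $|v|<n_0$, assertion (b) follows from $\Delta(vw)\le\Delta(w)$.
\end{proof}

\section{Dolgopyat type estimates}

In this section we prove Theorem 2. Adding a coboundary and a constant to $g$, we assume $L_g1=1$. Let $\mu$ be the probability measure with $L_g^*\mu=\mu$. By bounded distortion, $\mu([wk])\ge p_0\mu([w])$ for some $p_0>0$ and all words $wk$. Until the last paragraph of the section, constants depend on $g$ only through a bound for $\|g\|_\vartheta$.

We shall use the following \emph{trial estimate} twice. Suppose that at the times $e$ of a finite arithmetic progression of step $m$, a trial is made or not according to $x_0\dots x_e$. Suppose that its outcome is determined by $x_0\dots x_{e+m}$, and that it succeeds with conditional probability at least $p$. Then the probability of at least $l$ trials with at most $pl/4$ successes is at most $e^{-pl/4}$, also conditionally on the symbols up to the first time. Indeed, $2^{-\#\text{successes}}(1-p/2)^{-\#\text{trials}}$ is a supermartingale.

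\subsection{A scale function}
Fix $0<\alpha\le\min(\theta,\lambda^{20},\min\Delta(ij)/\max\Delta(ij))$ and put
\[
\omega(w)=\max\alpha^{|w|-|w'|}\Delta(w'),\qquad\omega'(w)=\max\alpha^{|w|-|w'|}U(\overline{w'}),
\]
where now $w'$ runs over \emph{all} subwords of $w$ with $|w'|\ge2$. Then $\omega(\bar w)=\omega(w)\ge\Delta(w)$. By Proposition 1(a) and the symmetry of $\Delta$, the ratio $\omega/\omega'$ is bounded above and below. Moreover, for all possibly empty words $v,z$,
\begin{equation}\label{scale}
\alpha^{|v|+|z|}\omega(w)\le\omega(vwz)\le\min(1,C\theta^{|v|+|z|})\,\omega(w).
\end{equation}
The lower bound is clear. Monotonicity follows from that of $\Delta$ and the last restriction on $\alpha$. For the exponential bound, by symmetry it suffices to treat $vw$. Apply Proposition 1(b) to the subwords which meet $v$ and contain at least two symbols of $w$. Subwords of $w$ contribute $\alpha^{|v|}\omega(w)$. Subwords $w'$ of $vw_0$ satisfy $\Delta(w')\le C\theta^{|w'|}$, so they contribute at most $C\theta^{|v|}\alpha^{|w|}\le C\theta^{|v|}\omega(w)$.

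The following quantity measures how far $\omega$ can fall below the decay rate $\lambda$:
\[
X(w)=\sup_z\log\frac{\lambda^{|z|}\omega(w)}{\omega(wz)}\ge0 .
\]
By monotonicity of $\omega$,
\begin{equation}\label{X}
X(wz)\le X(w)+|z|\log(1/\lambda).
\end{equation}

\begin{lem}
There are $m$ and $M_0$ such that $X(w)\le M_0$ when $|w|=2$, and every $w$ has at least one of the following properties:
\begin{enumerate}
\item[(i)] $\omega(wv)\le\alpha^{m/2}\omega(w)$ for all $v$ with $|v|=m$;
\item[(ii)] $X(wz)\le M_0$ for some $z$ with $|z|=2m$.
\end{enumerate}
\end{lem}

\begin{proof}
Lemma 2(a),(b) give $U(w)\ge c\lambda^{|w|}$ for all $w$, whence the first claim.

Let $m$ be large and suppose that (i) fails for $v$. Then $\omega'(wv)>\alpha^m\omega'(w)$. So the maximum defining $\omega'(wv)$ is attained at a suffix $w'$ of $wv'$, where $v'$ is a nonempty prefix of $v$. By maximality,
\[
U_\alpha(\overline{w'})=U(\overline{w'}),\qquad\alpha^{|wv'|-|w'|}U(\overline{w'})\ge\alpha^m\omega'(w).
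\]
Choose $x,x',y$ realizing $U(\overline{w'})$. By Proposition 1(c), $|u_{x,x'}|\ge U(\overline{w'})/2$ on $[y_0\dots y_m]$ if $m$ is large enough. Put $v''=y_1\dots y_{2m-|v'|}$ and $z=v'v''$. For every $z'$, Lemma 2(a) gives
\[
U(\overline{w'v''z'})\ge\tfrac12\lambda^{2m+|z'|}U(\overline{w'}).
\]
Hence $\omega(wzz')\ge c\lambda^{|z'|}\omega(w)\ge c\lambda^{|z'|}\omega(wz)$, which is (ii).
\end{proof}

For $x\in\Sigma$ write $\omega(i,j)$ and $X(i,j)$ for the values at $x_i\dots x_j$. Let $E(i,j,l)$ be the event that $X(i,j)\le M_0$ and $X(i,j')>M_0$ for all $j<j'\le j+l$. It is determined by $x_0\dots x_{j+l}$, and
\begin{equation}\label{exc}
\mu(E(i,j,l)\mid x_0\dots x_j)\le Ce^{-cl}.
\end{equation}
Indeed, on this event $\omega(i,j+l)\ge e^{-M_0}\lambda^l\omega(i,j)$. As $\alpha\le\lambda^{20}$, at most $l/(10m)+C$ of the words $x_i\dots x_{j+2mk}$, $0\le k<\lfloor l/2m\rfloor$, satisfy (i). Each of the others gives a trial, which succeeds if the next $2m$ symbols form the word $z$ in (ii). On $E(i,j,l)$ there are at least $l/(3m)-C$ trials and no success.

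\subsection{Useful words}
Let $R$ be a large integer, and let $t>0$ be large in terms of $R$. Call $w'$, with $|w'|\ge2$, \emph{useful} if there is a word $w=v'w'$ with $0\le|v'|\le R$ such that
\begin{equation}\label{useful}
\Delta(w)=\omega(w),\qquad\alpha^{2R+1}\le t\omega(w)\le1 .
\end{equation}

\begin{prop}
For every sufficiently large $R$ there are $C_0,c>0$ with the following property. Let $t$ be large and $n=2RJ\ge C_0\log t$ with $J$ an integer. Outside a set of measure $e^{-cn}$, the sequence $\sigma^{2kR}x$ begins with a useful word for at least $J/2$ values of $k\in\{1,\dots,J\}$.
\end{prop}

\begin{proof}
Put $\tau=\alpha^{2R}/t$ and $i_k=(2k-1)R$. Let $j_k$ be the least $j$ with $\omega(i_k,j)\le\tau$. By \eqref{scale}, for large $R$ and $t$,
\[
\omega(i_k,j_k)>\alpha\tau,\qquad c\log t\le j_k-i_k\le C_0\log t,\qquad j_{k+1}-j_k\ge c_1R,
\]
where $c_1\in(0,1]$ is independent of $R$. The last bound follows from $\omega(i_{k+1},j_k+l)\ge c\,\alpha^l\theta^{-2R}\tau$ for $l\ge0$. In particular $j_J\le2n$.

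Call $k$ \emph{good} if the maximum defining $\omega(i_k,j_k)$ is attained at a word $w=x_i\dots x_j$ with $i\le i_k+R$ and $j\ge j_k-R$. By maximality and \eqref{scale}, this $w$ satisfies \eqref{useful}. So $x_{2kR}\dots x_j$ is useful.

If $k<J$ is not good, we can remove $R$ symbols at one end and keep a maximizing subword. By monotonicity,
\[
\omega(i_{k+1},j_k-R)\ge\alpha^{-R}\omega(i_k,j_k)\ge\alpha^{1-R}\omega(i_{k+1},j_{k+1}).
\]
For all but $J/4$ values of $k$ we have $j_{k+1}-j_k\le16R$. For such a $k$ which is not good,
\[
X(i_{k+1},j_k-R)\ge\log(\lambda^{17R}\alpha^{1-R})\ge(3R-20)\log(1/\lambda)>M_0+R\log(1/\lambda).
\]
Go back to the last $j\le j_k-R$ with $X(i_{k+1},j)\le M_0$; it exists by Lemma 7. By \eqref{X}, the event $E(i_{k+1},j,l)$ occurs with $j+l=j_k-R$ and $l\ge R$.

Suppose that fewer than $J/2$ indices are good. We then have at least $J/5$ such intervals $(j,j+l]$, with right ends at least $c_1R$ apart. Their union has length at least $c_1n/10$, so some disjoint subfamily has total length at least $c_1n/20$. A disjoint family is specified by its sets of indices $k$, of left ends and of right ends. There are therefore at most $2^J(4eR)^{2J}$ possibilities. For each of them, successive conditioning in \eqref{exc} bounds the probability by $C^Je^{-c_2n}$, with $C,c_2$ independent of $R$. Since $J=n/2R$, the total is at most $e^{-c_2n/2}$ for large $R$.
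\end{proof}

\subsection{Cancellation}
Put $Q=L_{g+itf}^{2R}$, $L=L_g^{2R}$ and $d(w)=t\omega(w)+\vartheta^{|w|}$. By \eqref{scale}, $d(vw)\le C_1\vartheta^{|v|}d(w)$. For $x,x'\in[w]$ and any $v$, \eqref{roof} gives
\begin{equation}\label{dist}
t|f_{|v|}(vx)-f_{|v|}(vx')|\le d(w),\qquad|g_{|v|}(vx)-g_{|v|}(vx')|\le C_2d(w).
\end{equation}
Let $E_0\geq 1$ be a large constant depending only on $C_2$. Call a pair of functions $(\psi,H)$ \emph{admissible} if $H>0$, $|\psi|\le H$, and
\[
H(x)\le e^{E_0d(w)}H(x'),\qquad|\psi(x)-\psi(x')|\le E_0d(w)H(x)
\]
whenever $x,x'\in[w]$, $|w|\ge2$ and $d(w)\le2$. Fix $R$ so large that Proposition 2 applies, $E_0C_1\vartheta^R\le1/200$, and $C\theta^R\le1/8$ with $C$ from \eqref{scale}. From now on constants may depend on $R$, but not on $t$.

\begin{lem}
Let $t$ be large and $(\psi,H)$ admissible. There are a function $\chi:\Sigma\to[\frac12,1]$ and a set $W$ such that $(Q\psi,L(\chi H))$ is admissible and $L(\chi^2)\le1-c\mathbf 1_W$. For every useful word $w'$ with no useful proper prefix, $W$ contains a cylinder $[w'z]$ with $|z|=R$.
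\end{lem}

\begin{proof}
The cylinders $[w']$ in question are disjoint, so we treat them separately. Take $w=v'w'$ as in \eqref{useful} and put $\delta=t\omega(w)$. For large $t$ we have $\vartheta^{|w|}\le\delta$. Let $x,x',y,y'$ realize $\Delta(w)$. Choose $v^1,v^2$ of length $2R-|v'|\ge R$ and $z^1,z^2$ of length $R$ with
\[
y\in[w_0\overline{v^1}],\quad y'\in[w_0\overline{v^2}],\quad x\in[wz^1],\quad x'\in[wz^2].
\]
For $\xi\in[w]$ put $\phi(\xi)=t(f_{2R}(v^1\xi)-f_{2R}(v^2\xi))$. By \eqref{roof}, the difference of two values of $\phi/t$ is one of the four-term expressions defining $\Delta(w)$. Moving one of its four points inside the cylinder just specified changes it by at most $\Delta(v^lw)$ or $\Delta(wz^l)$, hence by at most $\omega(w)/8$. Therefore
\begin{equation}\label{phase}
\delta/2\le|\phi(\xi)-\phi(\xi')|\le\delta\qquad(\xi\in[wz^1],\ \xi'\in[wz^2]).
\end{equation}
In particular $v^1\ne v^2$.

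For $l=1,2$, let $a_l(\xi)$ and $b_l(\xi)$ be the terms of $Q\psi$ and $LH$ at $\sigma^{|v'|}\xi$ which come from the preimage $v^l\xi$. Note that $E_0d(v^lw)\le\delta/100$. We claim that for some $l$ and some $z\in\{z^1,z^2\}$,
\begin{equation}\label{gain}
|a_1+a_2|\le b_1+b_2-\eta_0b_l\quad\text{on }[wz],
\end{equation}
where $\eta_0>0$ is a small constant.

If $|\psi|\le H/2$ at some point of some $[v^lw]$, then $|\psi|\le3H/4$ on all of that cylinder, and \eqref{gain} follows. Otherwise $\arg\psi$ varies by at most $\delta/32$ on each $[v^lw]$. By \eqref{phase}, on at least one of $[wz^1]$, $[wz^2]$ the angle between $a_1$ and $a_2$ is everywhere at least $\delta/8$. There $|a_1+a_2|\le b_1+b_2-c\delta^2\min(b_1,b_2)$. Each $b_l$ varies by a bounded factor on $[w]$, and $\delta\ge\alpha^{2R+1}$. This gives \eqref{gain}.

Let $W$ be the union of the chosen cylinders $[w'z]$. Let $\chi=1-\eta_0$ on the chosen cylinders $[v^lwz]$ and $\chi=1$ elsewhere. Then $|Q\psi|\le L(\chi H)$ and $L(\chi^2)\le1-c\mathbf 1_W$.

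It remains to check the two regularity conditions on an arbitrary cylinder $[w]$ with $d(w)\le2$. Let $|v|=2R$. If $\chi$ is not constant on $[vw]$, then $w$ is a prefix of a chosen word $w'z$, so $d(w)\ge\alpha^{3R+1}$. Taking $\eta_0\le\alpha^{3R+1}/2$, we see that $\log\chi$ varies by at most $d(w)$ on $[vw]$. Also $E_0d(vw)\le d(w)$. With \eqref{dist} this gives, for $x,x'\in[w]$,
\[
L(\chi H)(x)\le e^{(C_2+2)d(w)}L(\chi H)(x'),\qquad|Q\psi(x)-Q\psi(x')|\le C_3d(w)LH(x),
\]
where $C_3$ depends only on $C_2$. Since $LH\le2L(\chi H)$, the choice $E_0=\max(C_2+2,2C_3)$ suffices.
\end{proof}

\begin{proof}[Proof of Theorem 2]
By complex conjugation we may assume $t>0$. First let $t$ be large, $\|\psi\|_\vartheta\le1$ and $n=2RJ\ge C_0\log t$. The pair $(\psi,1)$ is admissible. Lemma 8 gives admissible pairs $(Q^k\psi,H_k)$ and sets $W_k$, with $H_0=1$. By the Cauchy--Schwarz inequality, $H_k^2\le(1-c\mathbf 1_{W_k})L(H_{k-1}^2)$. Hence
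\begin{equation}\label{L2}
\int|Q^J\psi|^2d\mu\le\int\prod_{k=1}^J\big(1-c\mathbf 1_{W_k}(\sigma^{2kR}x)\big)\,d\mu(x).
\end{equation}

If $\sigma^{2kR}x$ begins with a useful word, let $x_{2kR}\dots x_{e_k}$ be the shortest one. Useful words satisfy $\alpha^{2R+1}\le t\omega\le\alpha^{-R}$. So by \eqref{scale} the map $k\mapsto e_k$ is at most $C$-to-one. By Proposition 2 it takes at least $cn$ values, outside a set of measure $e^{-cn}$.

Make a trial at time $e$ if $e=e_k$ for some $k$, and take the least such $k$. This is decided by $x_0\dots x_e$. The trial succeeds if the next $R$ symbols form the word $z$ prescribed by $W_k$, which has conditional probability at least $p_0^R$. Apply the trial estimate to each residue class of $e$ modulo $R$. It shows that, outside a set of measure $Ce^{-cn}$, we have $\sigma^{2kR}x\in W_k$ for at least $cn$ values of $k$. So \eqref{L2} is at most $Ce^{-cn}$.

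We now use two standard estimates \cite[Ch.~2]{PP}:
\[
\|L_g^n\varphi\|_\infty\le\int|\varphi|\,d\mu+Ce^{-cn}\|\varphi\|_\vartheta,\qquad
|L^n_{g+itf}\varphi|_\vartheta\le Ct\|\varphi\|_\infty+\vartheta^n|\varphi|_\vartheta .
\]
The first, with $\varphi=|Q^J\psi|$, gives $\|Q^{2J}\psi\|_\infty\le Cte^{-cn}$. The second then gives $\|Q^{3J}\psi\|_\vartheta\le Ct^2e^{-cn}$. All powers of $L_{g+itf}$ have norm at most $Ct$, so \eqref{dolg} follows for large $t$ and all $n$, with a suitable $A$.

Finally, suppose that $L_{g+itf}$ has spectral radius $1$ for some $t\ne0$. By \cite[Ch.~4]{PP}, $e^{itf}=e^{ia}\varphi\circ\sigma/\varphi$ with $a\in\R$, $\varphi\in\cF_\vartheta$ and $|\varphi|=1$. Taking powers, the spectral radius is $1$ at all integer multiples of $t$, contradicting what we have proved. Upper semicontinuity of the spectral radius now gives \eqref{dolg} on the remaining compact range of $t$, locally uniformly in $g$.
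\end{proof}

\section{Proofs of Theorem 1 and Corollary 1}

For real $g\in\cF_\theta$ put $Z_m(g,t)=\sum_{\sigma^mx=x}e^{g_m(x)+itf_m(x)}$. For small $|t|$, let $\Lambda(t)=e^{P(itf)}$ be the leading eigenvalue of $L_{itf}$.

\begin{lem}
For every sufficiently small $t_1>0$ there are $A,c>0$ such that, locally uniformly in $g$,
\begin{align*}
|Z_m(g,t)|&\le C|t|^Ae^{(P(g)-c)m}&&(|t|\ge t_1),\\
Z_m(0,t)&=\Lambda(t)^m+O(e^{(h_0-c)m})&&(|t|\le t_1).
\end{align*}
\end{lem}

\begin{proof}
Let $k=\lceil\epsilon m\rceil$ with $\epsilon>0$ small, and choose $x^w\in[w]$ for each $w$ of length $k$. Comparing a fixed point $x\in[w]$ of $\sigma^m$ with $x_0\dots x_{m-1}x^w$, we get
\[
Z_m(g,t)=\sum_{|w|=k}(L^m_{g+itf}\mathbf 1_{[w]})(x^w)+O\big((1+|t|)\theta^ke^{mP(g)}\big).
\]
There are at most $\kappa_0^k$ terms, and $\|\mathbf 1_{[w]}\|_\theta\le2\theta^{-k}$. So the first claim follows from Theorem 2.

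For small $|t|$, perturbation theory \cite[Ch.~4]{PP} gives
\[
L^m_{itf}\psi=\Lambda(t)^m\varphi_t\,l_t(\psi)+O(e^{(h_0-c)m}\|\psi\|_\theta),\qquad l_t(\varphi_t)=1 .
\]
Applying it in both $\cF_\theta$ and $\cF_{\sqrt\theta}$, we see that $\varphi_t$ is bounded in $\cF_\theta$ and $l_t$ is bounded on $\cF_{\sqrt\theta}$. Hence $l_t(\sum_w\varphi_t(x^w)\mathbf 1_{[w]})=1+O(\theta^{k/2})$, and the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem 1]
Put $\beta^2=2\frac{d^2}{ds^2}P(sf)|_{s=0}$. By Theorem 2, $f$ is not cohomologous to a constant, so $\beta^2>0$ \cite[Ch.~4]{PP}. Non-primitive orbits are few:
\[
S_n(t):=\sum_{|\gamma|\le n}e^{itT_\gamma}=\sum_{m\le n}\frac{Z_m(0,t)}m+O(ne^{h_0n/2}).
\]
Thus $|S_n(t)|\le C|t|^Ae^{(h_0-c)n}$ for $|t|\ge t_1$. For $|t|\le t_1$, with $t_1$ small, we have
\[
\sum_{m\le n}\frac{\Lambda^m}m=\frac{\Lambda^{n+1}}{n(\Lambda-1)}\Big(1+O\Big(\frac1n\Big)\Big),\qquad|\Lambda(t)|^2=e^{2h_0-\beta^2t^2/2+O(t^4)}.
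\]
Since $|\Lambda(t)/(\Lambda(t)-1)|$ is even in $t$, it follows that for $|t|\le t_1$
\[
|S_n(t)|^2=\frac{e^{2h_0(n+1)}}{(e^{h_0}-1)^2n^2}\Big(e^{-n\beta^2t^2/2}+O\big(n^{-1}e^{-n\beta^2t^2/4}+e^{-cn}\big)\Big).
\]

Let $\chi\ge0$ be smooth, supported in $[-1,1]$, with integral $1$, and let $\epsilon=e^{-\eta n}$. Set
\[
\varrho_n(z)=\sum_{|\gamma|,|\gamma'|\le n}\frac1\epsilon\chi\Big(\frac{z-T_\gamma+T_{\gamma'}}\epsilon\Big)=\frac1{2\pi}\int|S_n(t)|^2\hat\chi(\epsilon t)e^{itz}\,dt .
\]
The range $|t|\ge t_1$ contributes $O(\epsilon^{-2A-1}e^{2(h_0-c)n})$, which is $O(e^{(2h_0-c)n})$ if $(2A+1)\eta\le c$. For $|t|\le t_1$ we have $\hat\chi(\epsilon t)=1+O(\epsilon)$. Evaluating the Gaussian integral, we obtain, uniformly in $z\in\R$,
\[
\varrho_n(z)=\frac{e^{2h_0(n+1)}}{\sqrt{2\pi}\,\beta\,(e^{h_0}-1)^2n^{5/2}}\Big(e^{-z^2/2\beta^2n}+O\Big(\frac1n\Big)\Big).
\]
The number $\pi(n,[a,b])$ lies between the integrals of $\varrho_n$ over $[a+\epsilon,b-\epsilon]$, which may be empty, and over $[a-\epsilon,b+\epsilon]$. This proves \eqref{main}.
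\end{proof}

\begin{proof}[Proof of Corollary 1]
We have $P(-hf)=0$, and the zeta function $\zeta(s)=\prod_\gamma(1-e^{-sT_\gamma})^{-1}$ satisfies $\log\zeta(a+it)=\sum_mZ_m(-af,-t)/m$. By Lemma 9 the series converges and is $O(|t|^A)$ for $|a-h|\le c$, $|t|\ge1$. By Cauchy's estimate, $\zeta'/\zeta$ grows polynomially in a smaller region of this form. Near the remaining compact part of the line $\operatorname{Re}s=h$, the function $\zeta$ is analytic and nonzero except for a simple pole at $h$, by Lemma 9 and \cite[Ch.~6]{PP}. The contour shift of \cite{PoS1} now applies, the counting function being integrated enough times to absorb the polynomial growth.
\end{proof}

\section{Open problems}

Two questions remain. The first concerns regularity. The conditional theorem of \cite{PS1} is stated for $C^3$ boundaries, whereas we assume that they are $C^\infty$. The order $r$ in Sect.~3 grows with $\log\lambda/\log\theta$, so the method gives no finite order of smoothness which works for all obstacles. We do not know whether Theorems 1 and 2 hold for every $C^3$ obstacle when $N\ge3$.

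The second concerns the exponent $\eta$, for which the compactness arguments of Sect.~3 give no explicit value. The pairs $(\gamma,\gamma)$ show that \eqref{main} fails at $a=b=0$ when $\eta\ge h_0$. So the exponential scale in Theorem 1 is the right one, but the best exponent is unknown.

\end{document}
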